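\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hk}{\mathsf{h}_{\mathbf{k}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Mp}{Mp}

\begin{document}

\title[Nonvanishing of Canonical Hecke $L$-Functions]{Siegel Theta Functions and the Nonvanishing of Canonical Hecke $L$-Functions}
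\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for all but finitely many Weyl CM fields of a given degree, every canonical Hecke character of weight one and root number $+1$ has a nonzero central value. The totally real subfield is allowed to vary. The theorem also covers bounded twists and, under a condition on torsion in the class group, higher weights.

For non-biquadratic quartic CM fields there are no exceptions at all in weight one. This extends the theorem of Montgomery--Rohrlich to degree four.

The proof shows that one vanishing value forces a linear relation of bounded length among values of Siegel theta functions, valid along a whole class group orbit. Such relations are excluded by point counting and functional transcendence.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The canonical Hecke characters of imaginary quadratic fields, singled out by Rohrlich \cite{Roh80a}, govern the arithmetic of the $\Q$-curves of Gross \cite{Gro80}. Their central values obey the simplest possible rule: by a theorem of Montgomery and Rohrlich \cite{MR82}, they vanish only when the root number forces them to. Miller and T.~Yang \cite{MY00} proved the companion statement for central derivatives. Rohrlich \cite{Roh82} defined canonical characters over general CM fields, and the basic question is whether the rule persists there.

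Rodriguez Villegas and T.~Yang \cite{RY99} expressed such central values through Hilbert theta functions at CM points. Masri and T.~Yang \cite{MY11} combined this formula with equidistribution to obtain a first moment and quantitative nonvanishing. Recently L.~Yang \cite{LY26} approached the first moment by spectral reciprocity. For CM extensions $E$ of a fixed totally real field $F$, that paper gives $\gg_{F,\varepsilon}D_{E/F}^{(1-2\vartheta)/12-\varepsilon}$ nonzero values, with $\vartheta\leq 7/64$, in a family of size $D_{E/F}^{1/2+o(1)}$. These moment results keep $F$ fixed, and they do not decide whether a given value is nonzero.

In this paper we prove nonvanishing for \emph{every} member of the family, uniformly in $F$.

\subsection{Nonvanishing in Every Degree}
Let $E$ be a CM field of degree $2d$ with maximal totally real subfield $F$, and let $\eta$ be the quadratic character of $E/F$. A unitary Hecke character $\chi$ of $E$ is \emph{self-dual} if $\chi|_{\A_F^\times}=\eta$. Its root number $\epsilon(\chi)$ is then $\pm1$, and there is a unique CM type $\Phi=\{\sigma_1,\dots,\sigma_d\}$ with
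\[
\chi_\infty(z)=\prod_{j=1}^d\Big(\frac{\sigma_jz}{|\sigma_jz|}\Big)^{m_j},\qquad m_j=2k_j+1,\quad k_j\in\Z_{\geq0}.
\]
Put $m=\gcd(m_1,\dots,m_d)$. We say that $\chi$ has \emph{weight one} if every $m_j$ is $1$.

As in \cite{LY26}, we call $\chi$ \emph{canonical} if $D_{E/F}$ is odd, the conductor of $\chi$ is the relative different $\mathfrak D_{E/F}$, and all $k_j$ have a common value $k$. In this case
\begin{equation}\label{sign}
\epsilon(\chi)=(-1)^{kd}\Big(\frac{2}{D_{E/F}}\Big);
\end{equation}
cf.\ \cite{Roh82}. Indeed, the local root numbers of $\chi$ and $\eta$ differ by $(-1)^k$ at each real place and by $\eta_v(2)$ at each ramified finite place, and they agree elsewhere.

Call $E$ \emph{generic} if the Galois closures satisfy $[\widetilde E:\widetilde F]=2^d$. Weyl CM fields are generic. So is every CM field whose discriminant has a simple prime factor; see \S\ref{sec2.3}.

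\begin{thmx}\label{thmA}
Fix $d\geq2$ and $N\geq1$. For all but finitely many generic CM fields $E$ of degree $2d$, the following holds. Let $\chi$ be a self-dual Hecke character of $E$ such that
\begin{equation}\label{hyp}
\operatorname{cond}(\chi)\mid N\mathfrak D_{E/F},\qquad \max_jk_j\leq N,\qquad \#\Cl_{E/F}[m]\leq N.
\end{equation}
Then $L(1/2,\chi)\neq0$ if and only if $\epsilon(\chi)=1$.
\end{thmx}

\begin{remark}[The Hypotheses]
The last condition in \eqref{hyp} is empty when $m=1$. Thus Theorem~\ref{thmA} applies to all canonical characters of weight one and to their quadratic twists of bounded conductor. It also allows $E/F$ to ramify above $2$. In parallel weight $2k+1$, the last condition is a weaker form of the hypothesis $(2k+1,h_E)=1$ familiar from the imaginary quadratic case \cite{Roh80b}.
\end{remark}

\subsection{Quartic and Sextic Fields}
In degree four the exceptional set for canonical characters of weight one is empty.

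\begin{thmx}\label{thmB}
Let $E$ be any quartic CM field that is not biquadratic. Then $L(1/2,\chi)\neq0$ for every canonical character $\chi$ of $E$ of weight one and root number $+1$.
\end{thmx}

By \eqref{sign}, the condition on the root number holds when $D_{E/F}\equiv1\pmod 8$. Theorem~\ref{thmB} follows from a geometric criterion. To a canonical $\chi$ of weight one and root number $+1$, we attach in \S\ref{sec3.3} finitely many principally polarized abelian varieties $A_t$ with complex multiplication by $\cO_E$, each with a distinguished even theta constant.

\begin{thmx}\label{thmC}
Suppose that $E$ is quartic and not biquadratic, or that some prime $p\geq5$ divides $D_E$ exactly once. Let $\chi$ be canonical of weight one, with $\epsilon(\chi)=1$. Then $L(1/2,\chi)=0$ if and only if the distinguished theta constant of every $A_t$ vanishes.

In particular, if $d=3$ and $L(1/2,\chi)=0$, then every $A_t$ is the Jacobian of a hyperelliptic curve.
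\end{thmx}

Such Jacobians appear to be very rare. The numerical search in \cite{DIS} found them for $17$ of $494{,}386$ sextic Weyl CM fields.

\subsection{Ranks of Abelian Varieties}
A self-dual $\chi$ of weight one induces a Hilbert newform over $F$ of parallel weight two and trivial central character. When $d$ is odd, this form has an associated abelian variety $A_\chi$ over $F$. By \cite[Theorem A]{Zha01} (see also \cite{Nek07}), if $L(1/2,\chi)\ne0$ then the Mordell--Weil and Tate--Shafarevich groups of $A_\chi/F$ are finite. Hence Theorem~\ref{thmA} has the following consequence.

\begin{cor}
Fix an odd $d\geq3$. For all but finitely many generic CM fields of degree $2d$, and every canonical $\chi$ of weight one and root number $+1$, the variety $A_\chi/F$ has rank zero and finite Tate--Shafarevich group.
\end{cor}

\subsection{Further Remarks}

\begin{remark}[Sources of the Method]
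The use of Galois conjugacy among unramified twists goes back to Rohrlich \cite{Roh80b}. The link with theta functions is due to \cite{Rog92,TY97,RY99}. The closest earlier work on Theorems~\ref{thmB} and \ref{thmC} is \cite{TY98}, which relates central values over non-biquadratic quartic fields to theta functions on Hilbert modular surfaces.

Our starting point is that all these Hilbert theta functions come from finitely many theta functions on $\mathrm{Sp}_{2d}$, which do not depend on $F$. We then follow the Pila--Zannier strategy \cite{PZ08}, with class group orbits in place of Galois orbits. The Andr\'e--Oort conjecture was applied to nonvanishing over a fixed totally real field in \cite{BH16,BuT}; we do not use it.
\end{remark}

\begin{remark}[Non-generic Fields]
Some condition on $E$ is necessary. Let $\chi_0$ be the canonical character of weight one of $\Q(\sqrt{-11})$, whose root number is $-1$. Let $F$ be any real quadratic field unramified at $11$. The base change $\chi$ of $\chi_0$ to $F(\sqrt{-11})$ is canonical with root number $+1$, yet $L(s,\chi)$ has the factor $L(s,\chi_0)$ and vanishes at $s=1/2$.
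\end{remark}

\begin{remark}[Scope]
We prove nothing about $L'(1/2,\chi)$ when $\epsilon(\chi)=-1$, and the finiteness in Theorem~\ref{thmA} is ineffective. No result of \cite{LY26} is used. We note that the Jacobi symbol in \eqref{sign} is absent from the sign recorded there.
\end{remark}

\subsection{Outline of the Paper}
\begin{itemize}
\item In \S\ref{sec2} we show that one vanishing central value forces vanishing along a subgroup of twists of bounded index.
\item In \S\ref{sec3} we convert this into a relation among theta values, and prove Theorems~\ref{thmB} and \ref{thmC}.
\item In \S\ref{sec4} and \S\ref{sec5} we show that such a relation cannot hold along a semialgebraic arc issuing from one of our CM points.
\item In \S\ref{sec6} we produce such an arc by counting, and prove Theorem~\ref{thmA}.
\end{itemize}

\subsection{Notation}
We write $D_E$ for the absolute value of the discriminant, $D_{E/F}=D_E/D_F^2$, and $\Cl_{E/F}$ for the cokernel of $\Cl_F\to\Cl_E$. Galois closures are taken in $\C$. The roots of unity of a field $L$ form the group $\mu_L$, and we put $\mu_\infty=\mu_{\C}$ and $\cQ=\{q\in\C:q^2\in\Q^\times\}$. The adele ring of $\Q$ is $\A=\A_f\times\R$. Implied constants depend only on $d$ and $N$.

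If $E$ is generic, then for each $j$ there is $s_j\in\Gal(\widetilde E/\Q)$ that interchanges $\sigma_j$ and $\overline\sigma_j$ and fixes the other embeddings of $E$.

Let $T$ be the $\Q$-torus with $T(\Q)=\{t\in E:t\bar t=1\}$, and let $T_v$ be its group of points at a place $v$ of $F$. Let $K_T$ be the maximal compact subgroup of $T(\A_f)$, and put
\[
\cC=T(\Q)\backslash T(\A_f)/K_T.
\]
For a local or global character $\xi$ of $T$, put $\xi_E(x)=\xi(x/\bar x)$.

Let $G=\mathrm{Sp}_{2d}$, and let $\Mp$ denote its metaplectic double cover. The Siegel space $\mathbb H$ embeds in the Lagrangian Grassmannian by $Z\mapsto\{(Zv,v):v\in\C^d\}$. We write $o=iI_d$ for its base point and $\mathfrak F$ for Siegel's fundamental domain.

\section{Galois Conjugates of Self-Dual Characters}\label{sec2}

The main result of this section is the following.

\begin{prop}\label{prop2.1}
Suppose that $L(1/2,\chi)=0$. Then $L(1/2,\chi\xi_E)=0$ for every character $\xi$ of $\cC/\mathcal G$, where the subgroup $\mathcal G\subset\cC$ can be chosen as follows.
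\begin{enumerate}
\item[(a)] If $E$ is generic and \eqref{hyp} holds, then $\#\mathcal G\ll1$.
\item[(b)] Under the hypotheses of Theorem~\ref{thmC}, $\mathcal G=1$.
\end{enumerate}
\end{prop}

\subsection{Values of $\chi$}
For a finite idele $x$ of $E$, let $[x]\in\cC$ be the class of $x/\bar x$, and let $\mathfrak b_x$ be the ideal generated by $x/\bar x$. Then $[x]=1$ exactly when $\mathfrak b_x$ has a generator in $T(\Q)$. By Hilbert 90, the map $x\mapsto[x]$ is surjective with kernel $E^\times U$. Here $U$ is generated by the finite ideles of $F$, the group $\widehat{\cO}_E^\times$, and the groups $E_v^\times$ for $v$ ramified in $E/F$.

Thus $\cC$ is the quotient of $\Cl_{E/F}$ by the classes of the ramified primes, each of order at most two. The Brauer--Siegel theorem and the inequality $D_E/D_F\geq D_E^{1/2}$ give
\begin{equation}\label{size}
\cC[m]\simeq\Cl_{E/F}[m],\qquad \#\cC\gg D_E^{1/5}.
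\end{equation}
Under \eqref{hyp}, the group $\chi(U)$ has bounded order. If $\chi$ is canonical, then $\chi(U)\subset\mu_4$.

Let $R=\widetilde E$ in case (a), and let $R$ be the reflex field of $\Phi$ in case (b). For $\alpha\in E^\times$, viewed as a finite idele,
\[
\chi(\alpha)=\sqrt{N_{E/\Q}\alpha}\;\prod_j(\sigma_j\alpha)^{-k_j-1}(\overline\sigma_j\alpha)^{k_j}\in\cQ R^\times.
\]
Hence every value $\chi(x)$ has a power in $R$. We also have an equality of fractional ideals
\begin{equation}\label{ideal}
(\chi(x)^2)=\prod_j\sigma_j(\mathfrak b_x)^{-m_j},
\end{equation}
because it holds on the subgroup $E^\times U$ of finite index.

For a field $K$ with $R(\cQ,\chi(U))\subset K\subset R(\mu_\infty)$, define the subgroup
\[
\cC(K)=\{[x]:\chi(x)\in K\}.
\]
Put $\cC_\infty=\cC(R(\mu_\infty))$.

\begin{lemma}\label{lem2.2}
Suppose that $\cC_\infty$ is killed by $e$ and that $\mu_e\subset K$. If $L(1/2,\chi)=0$, then $L(1/2,\chi\xi_E)=0$ for every character $\xi$ of $\cC/\cC(K)$.
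\end{lemma}

\begin{proof}
For $\tau\in\Gal(\overline\Q/K)$, the formula $\xi_\tau([x])=\tau(\chi(x))/\chi(x)$ defines a character of $\cC$, and $\xi_{\tau\tau'}=\xi_\tau\cdot\tau(\xi_{\tau'})$. The conjugate by $\tau$ of the algebraic Hecke character $\chi|\cdot|^{1/2}$ is $\chi(\xi_\tau)_E|\cdot|^{1/2}$. Critical values of conjugate algebraic Hecke characters of a CM field vanish simultaneously, by Blasius's proof of Deligne's conjecture for them \cite{Bla86}. So it suffices to show that $\xi=\xi_\tau$ for some $\tau$.

Since $\mu_e\subset K$, the map $\tau\mapsto\xi_\tau|_{\cC_\infty}$ is a homomorphism. The common kernel of its image is $\cC(K)$. Hence $\xi_{\tau'}=\xi$ on $\cC_\infty$ for some $\tau'$. On $\Gal(\overline\Q/R(\mu_\infty))$ the map $\tau\mapsto\xi_\tau$ is itself a homomorphism, and the common kernel of its image is $\cC_\infty$. Hence $\xi/\xi_{\tau'}=\xi_\tau$ for some $\tau$ in this group. Then $\xi=\xi_{\tau\tau'}$.
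\end{proof}

\begin{lemma}\label{lem2.3}
Let $w=\#\mu_R$. If $\beta\in R(\mu_\infty)^\times$ has a power in $R$, then $\beta^w\in\mu_\infty R^\times$.
\end{lemma}

\begin{proof}
Choose a multiple $n$ of $w$ with $\beta^n\in R$ and $\beta\in R(\mu_n)$. Let $\tau\in\Gal(R(\mu_n)/R)$ act on $\mu_n$ by the exponent $a_\tau$, and put $c_\tau=\tau\beta/\beta\in\mu_n$. The Galois group is abelian, so $c_{\tau'}^{\,a_\tau-1}=\tau'c_\tau/c_\tau$ for all $\tau'$. This says that $\beta^{a_\tau-1}/c_\tau\in R$. The greatest common divisor of $n$ and all the $a_\tau-1$ is $w$.
\end{proof}

\subsection{Proof of Proposition \ref{prop2.1}(a)}
For a Galois CM field $L\supset\widetilde E$, let $\cC_L$ be the group of classes $[x]$ with $\chi(x)\in\mu_\infty\cQ L^\times$. We claim that
\begin{equation}\label{cap}
\#\cC_L\leq\#\cC[m]\cdot\#H^1(\Gal(L/\sigma_1E),\mu_L).
\end{equation}
Write $\chi(x)=\zeta qb$ with $\zeta\in\mu_\infty$, $q\in\cQ$ and $b\in L^\times$. Then $b\bar b\in\Q$. Extend $s_j$ to $L$. The element $s_jb/b$ has absolute value one, and by \eqref{ideal} it generates $\sigma_j(\mathfrak b_x)^{m_j}$. Now apply automorphisms carrying $\sigma_j$ to $\sigma_1$, and use B\'ezout's identity. We obtain $\gamma\in L$ with $\gamma\bar\gamma=1$ and $(\gamma)=\sigma_1(\mathfrak b_x)^m$.

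By Kronecker's theorem, a unit of $L$ of absolute value one lies in $\mu_L$. So $\tau\mapsto\tau\gamma/\gamma$ is a $\mu_L$-valued cocycle on $\Gal(L/\sigma_1E)$. Its class depends only on $[x]$, and does so multiplicatively. If the class is trivial, then $\gamma\in\mu_L\cdot\sigma_1E^\times$, and so $[x]^m=1$. This proves \eqref{cap}.

By Lemma~\ref{lem2.3} we have $\cC_\infty^w\subset\cC_{\widetilde E}$. By \eqref{cap}, the exponent $e$ of $\cC_\infty$ is therefore bounded. Let $K=\widetilde E(\cQ,\chi(U),\mu_e)$. The group $\Gal(K/\Q)$ has bounded exponent, so $\mu_K$ has bounded order. Put $L=\widetilde E(\mu_K)$. This field has bounded degree, and $K=L(\cQ)$.

If $\chi(x)\in K$, then $\tau\mapsto\tau\chi(x)/\chi(x)$ is a homomorphism $\Gal(K/L)\to\mu_K$. It takes values in $\pm1$, so $\chi(x)\in\cQ L^\times$ by Kummer theory. Thus $\mathcal G=\cC(K)$ lies in $\cC_L$ and has bounded order. Lemma~\ref{lem2.2} completes the proof. \qed

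\subsection{Proof of Proposition \ref{prop2.1}(b)}\label{sec2.3}
If $E=\Q(\zeta_5)$ then $\cC=1$, so we exclude this field.

If a prime $p$ divides $D_E$ exactly once, then an inertia group at $p$ is generated by a transposition of the embeddings of $E$. This transposition commutes with complex conjugation, so it is some $s_j$. By conjugation, every $s_j$ exists and generates an inertia group at $p$. In particular $E$ is generic.

We next check that $\mu_{\widetilde E}=\{\pm1\}$. If $p\geq5$ divides $D_E$ exactly once, then the ramification index at $p$ is $2<p-1$. So $\mu_{\widetilde E}$ has order prime to $p$, is fixed by every $s_j$, and is real. If $E$ is quartic and not Galois, then the maximal abelian subfield of $\widetilde E$ is real. The only cyclic quartic field with more than two roots of unity is $\Q(\zeta_5)$.

We claim that
\begin{equation}\label{exact}
\chi(x)\in\mu_\infty\cQ R^\times\quad\Longrightarrow\quad[x]=1.
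\end{equation}
Write $\chi(x)=\zeta qb$ with $b\in R$. Choose $s\in\Gal(\widetilde E/\Q)$ with $s\Phi=\{\overline\sigma_1,\sigma_2,\dots,\sigma_d\}$, taking $s=s_1$ when $E$ is generic. Such an $s$ also exists in the cyclic quartic case, where the Galois group permutes the CM types transitively. By \eqref{ideal}, $\gamma=sb/b$ generates $\sigma_1(\mathfrak b_x)$, and $\gamma\bar\gamma=1$. It remains to show that $\gamma\in\sigma_1E$.
\begin{itemize}
\item Suppose that $E$ is cyclic quartic. Then $\widetilde E=\sigma_1E$.
\item Suppose that $E$ is quartic and not Galois. Then $\sigma_1E$ is the fixed field of $s_2$, and $s_2\gamma=\bar b/\overline{s_1b}=\bar\gamma^{-1}=\gamma$.
\item Suppose that $p\geq5$ divides $D_E$ exactly once. Since $\mu_{\widetilde E}=\{\pm1\}$, the element $\gamma^2$ lies in $\sigma_1E$, where it generates the square of an ideal. So $\sigma_1E(\gamma)/\sigma_1E$ is unramified above $p$, and $s_2,\dots,s_d$ fix $\gamma$. The group $\Gal(\widetilde E/\sigma_1E)$ is generated by these and by its elements that preserve $\Phi$. The latter fix $b$ and commute with $s_1$, so they also fix $\gamma$.
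\end{itemize}
This proves \eqref{exact}.

By Lemma~\ref{lem2.3} and \eqref{exact}, the group $\cC_\infty$ is killed by $2$. So Lemma~\ref{lem2.2} applies with $K=R(\cQ)$, and we must show that $\cC(K)=1$. Let $\beta=\chi(x)\in K$. By Lemma~\ref{lem2.3}, write $\beta=\zeta\beta'$ with $\zeta\in\mu_\infty$ and $\beta'^2\in R$. Since $x^2\in E^\times U$ and $\chi(U)\subset\mu_4$, we have $\beta^4\in R$. Hence $\zeta^4\in\mu_R$, and $\zeta\in\mu_8\subset K$. Therefore $\beta'\in K$, and Kummer theory gives $\beta'\in\cQ R^\times$. By \eqref{exact}, $[x]=1$. \qed

\section{Central Values and Theta Values}\label{sec3}

\subsection{The Weil Representation}
Let $\psi$ be the character of $\A/\Q$ that equals $e^{2\pi ix}$ on $\R$. Let $(\rho,\cS)$ be the Heisenberg representation of a rational symplectic space $W$ of dimension $2d$. In a symplectic basis, $\cS=\cS(\A^d)$ and
\[
\rho(u,v)\phi(x)=\psi(u\cdot x-\tfrac12u\cdot v)\,\phi(x-v).
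\]
The functional $\Theta(\phi)=\sum_{x\in\Q^d}\phi(x)$ does not depend on the basis. The group $\Mp(\A)$ acts on $\cS$, commuting with the parity operator $\phi(x)\mapsto\phi(-x)$. Each $\gamma\in G(\Q)$ has a lift $\gamma_f\gamma_\infty$ that preserves $\Theta$.

For $\delta\in E^\times$ with $\bar\delta=-\delta$, we take $W=E$ and
\[
\langle x,y\rangle_F=\Tr_{E/F}(\delta x\bar y),\qquad \langle x,y\rangle=\Tr_{F/\Q}\langle x,y\rangle_F.
\]
Then $T$ is a maximal torus of $\mathrm{Sp}(W)$. A symplectic $F$-basis identifies $\cS$ with $\cS(\A_F)=\bigotimes'_v\cS_v$, and $\Theta$ with summation over $F$.

Kudla's splitting \cite{Kud94} attached to $\chi$ gives a representation $\omega=\otimes_v\omega_v$ of $T(\A)$ on $\cS$, in which $T(\Q)$ preserves $\Theta$. We say that a character $\xi$ \emph{occurs} in $\omega_v$ if $\operatorname{Hom}_{T_v}(\omega_v,\xi)\ne0$. We use three known facts. The first is read off from the explicit splitting \cite{Kud94,TY97}. For the other two see \cite{Rog92,HKS96,TY97}, or the one-dimensional case of \cite[Theorems 1.2 and 1.4]{BFG}.

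\begin{enumerate}
\item[(W1)] The operator $\omega_v(t)$ is a metaplectic lift of $t$ multiplied by an element of $\mu_8\,\chi_v(E_v^\times)$. At a split place, in a symplectic basis of eigenvectors, $a\in T_v\simeq F_v^\times$ acts by $\phi(x)\mapsto\lambda(a)|a|^{1/2}\phi(ax)$, where $\lambda$ is one of the two components of $\chi_v$. At the $j$-th real place, $T_v\simeq\mathrm{SO}(2)$ acts on the $n$-th Hermite function with weight $\pm\frac{m_j}2\pm(n+\frac12)$, the signs being independent of $n$.
\item[(W2)] We have $\dim\operatorname{Hom}_{T_v}(\omega_v,\xi)\leq1$. At a split place every $\xi$ occurs. At a nonsplit place, $\xi$ occurs if and only if $\epsilon(\frac12,\chi_v^{-1}\xi_E,\psi_{\delta,v})=1$. Here $\psi_\delta(x)=\psi(\Tr_{E/\Q}(c\delta x))$, and $c\in\Q^\times$ is a normalizing constant whose value will not matter.
\item[(W3)] For a character $\xi$ of $T(\Q)\backslash T(\A)$, the functional
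\[
\phi\mapsto\int_{T(\Q)\backslash T(\A)}\Theta(\omega(t)\phi)\,\xi(t)\,dt
\]
is nonzero if and only if every $\xi_v^{-1}$ occurs and $L(1/2,\chi\xi_E)\neq0$.
\end{enumerate}

Assume from now on that $\epsilon(\chi)=1$. The signs in (W2) for $\xi=1$ have product $\epsilon(\chi)$, and replacing $\delta$ by $a\delta$ multiplies them by $\eta_v(a)$. By class field theory, we can and do choose $\delta$ so that the trivial character occurs at every place.

Define a symplectic isomorphism $g:\R^{2d}\to W_\R$ by
\begin{equation}\label{frame}
g^{-1}w=\Big(\big(\sqrt{2|\sigma_j\delta|}\,\operatorname{Re}\sigma_jw\big)_j,\ \big(\pm\sqrt{2|\sigma_j\delta|}\,\operatorname{Im}\sigma_jw\big)_j\Big),
\end{equation}
where the $j$-th sign is that of $\operatorname{Im}\sigma_j\delta$. It carries $\mathrm{SO}(2)^d$ to $T(\R)$. Let $\hk\in\cS(\R^d)$ be the product of the Hermite functions of indices $k_1,\dots,k_d$.

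\subsection{Construction of the Test Vector}

\begin{prop}\label{prop3.1}
There are an integer $M\geq 1$ and a finite set $\mathcal F\subset\cS(\A_f^d)$, stable under the preimage of $G(\widehat\Z)$ and depending only on $d$ and $N$, with the following property. If $\operatorname{cond}(\chi)\mid N\mathfrak D_{E/F}$, then there are a self-dual lattice $\Lambda\subset W$ with $M\cO_E\Lambda\subset\Lambda$, and a nonzero even pure tensor $\phi=\otimes_v\phi_v$ fixed by $K_TT(\R)$, such that in a symplectic basis of $\Lambda$
\[
\phi=\phi_f\otimes\tilde g\,\hk,\qquad\phi_f\in\mathcal F.
\]
Here $\tilde g\in\Mp(\R)$ is a lift of $g$. If $\chi$ is canonical, we may take $M=1$ and arrange that $\rho(x)\phi_f=\pm\phi_f$ for all $x\in\Lambda\otimes\widehat\Z$.
\end{prop}

The point is that the odd primes dividing $\mathfrak D_{E/F}$ do not contribute to the level of $\phi_f$. This is the content of the next lemma; for odd $v$ compare \cite{TY98b}.

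\begin{lemma}\label{lem3.2}
Let $v$ be finite. Suppose that $\chi_v$ is unramified, or that $v$ is odd and ramified in $E$ and $\chi_v$ has conductor exponent one. Then there are a self-dual $\cO_{E_v}$-lattice $\Lambda_v$ and a nonzero $\phi_v\in\cS_v$, fixed by the maximal compact subgroup of $T_v$, such that $\rho(x)\phi_v=\pm\phi_v$ for all $x\in\Lambda_v$.
\end{lemma}

\begin{proof}
If $v$ is split, take the characteristic function of $\cO_{F_v}$ in the model of (W1). In the other cases, let $T_v^{(1)}$ be the subgroup of $T_v$ of elements congruent to $1$ modulo the maximal ideal.

Suppose that $v$ is inert; it may divide $2$. Of the two classes of $\delta$ modulo local norms, exactly one admits a self-dual $\cO_{E_v}$-lattice. By (W2), the trivial character also occurs for exactly one. So it suffices to assume that $\Lambda_v$ exists and to construct $\phi_v$.

Choose $u\in\cO_{E_v}$ with $u+\bar u=1$, and put $\mathsf e(x)=\psi(\frac12\langle ux,x\rangle)$ for $x\in\Lambda_v$. This function is $T_v$-invariant and takes the values $\pm1$. It satisfies $\mathsf e(x)\mathsf e(y)=\psi(\frac12\langle x,y\rangle)\mathsf e(x+y)$, because
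\[
\langle ux,y\rangle+\langle uy,x\rangle=\langle x,y\rangle-2\langle\bar ux,y\rangle.
\]
By the Stone--von Neumann theorem there is a unique line $\C\phi_v$ on which each $\rho(x)$, $x\in\Lambda_v$, acts by $\mathsf e(x)$. Moreover,
\[
\cS_v=\bigoplus_{y\in W_v/\Lambda_v}\C\,\rho(y)\phi_v.
\]
Let $\lambda$ be the character by which $T_v$ acts on $\phi_v$. The other lines are permuted by $T_v$, with stabilizers inside $T_v^{(1)}$. Write $n(\xi)$ for the multiplicity of $\xi$ in $\omega_v$. It follows that $n(\xi)-\mathbf 1_{\xi=\lambda}$ is unchanged when $\xi$ is multiplied by a character $\nu$ of $T_v/T_v^{(1)}$.

On the other hand, $\epsilon(\frac12,\xi_E,\psi_{\delta,v})=1$ by Fr\"ohlich--Queyrut \cite{FQ73}, and $\chi_v$ is unramified. So by (W2), $n(\xi)$ depends only on the conductor of $\xi_E$. Suppose that $\lambda\neq1$. The group $T_v/T_v^{(1)}$ has at least three elements, so we can choose $\nu\neq1,\lambda^{-1}$. Then $\lambda_E$ and $(\lambda\nu)_E$ have the same conductor, while $n(\lambda\nu)=n(\lambda)-1$. This contradiction shows that $\lambda=1$.

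Suppose finally that $v$ is ramified. Both $\delta$ and the different of $E_v$ over $\Q_p$ have odd valuation. So $\Lambda_v$ exists, and $\psi_{\delta,v}$ has even conductor exponent. Let $\phi_v$ span the line fixed by $\rho(\Lambda_v)$, and let $T_v=\{\pm1\}\times T_v^{(1)}$ act on it by $\lambda$. Since $v$ is odd, metaplectic lifts of elements of $\mathrm{Sp}(\Lambda_v)$ act on $\phi_v$ by $\pm1$ \cite[Chapter 2]{MVW87}. As $\chi_v^4=1$, (W1) gives $\lambda^8=1$. So $\lambda$ is trivial on the pro-$p$ group $T_v^{(1)}$.

If $\lambda\neq1$, then $\lambda_E$ is the unramified quadratic character. Twisting by it changes the sign of $\epsilon(\frac12,\chi_v^{-1},\psi_{\delta,v})$, because the two conductor exponents have odd sum. But $1$ and $\lambda$ both occur, which contradicts (W2). Hence $\lambda=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop3.1}]
By (W1) and the choice of $\delta$, the vector $\tilde g\hk$ is fixed by $T(\R)$. For $v\nmid2N$ we use Lemma~\ref{lem3.2}, with $\Lambda_v=\cO_{E_v}$ for almost all $v$. For a prime $p\nmid2N$, the vector $\otimes_{v\mid p}\phi_v$ is then proportional to $\mathbf 1_{\Z_p^d}$ in every symplectic basis of $\bigoplus_{v\mid p}\Lambda_v$.

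For $v\mid2N$, consider the following data: the extension $E_v/F_v/\Q_p$, the class of $\delta$ modulo norms, and the restriction of $\chi_v$ to $U\cap E_v^\times$. They fall into finitely many isomorphism classes, and they determine the action of the maximal compact subgroup of $T_v$. For each class, fix a self-dual $\Z_p$-lattice and a nonzero vector fixed by that subgroup. Such a vector exists by the choice of $\delta$ if $v$ is nonsplit, and by (W1) if $v$ is split. A smooth vector has a finite orbit under a compact group, so we obtain $M$ and $\mathcal F$. If $\chi$ is canonical, we use Lemma~\ref{lem3.2} at every finite place instead.

Finally, $\omega(-1)$ and the parity operator both conjugate $\rho(w)$ to $\rho(-w)$ and preserve $\Theta$. They are therefore equal, and $\phi$ is even.
\end{proof}

The function $\theta(t)=\Theta(\omega(t)\phi)$ on $T(\A)$ factors through $\cC$. By (W3), Proposition~\ref{prop2.1} and Fourier inversion on $\cC/\mathcal G$,
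\begin{equation}\label{relation}
L(1/2,\chi)=0\quad\Longrightarrow\quad\sum_{t\in\mathcal G}\theta(t_0t)=0\quad\text{for every }t_0\in\cC.
\end{equation}

\subsection{Proof of Theorems \ref{thmB} and \ref{thmC}}\label{sec3.3}
Let $\chi$ be canonical of weight one with $\epsilon(\chi)=1$, and let $t$ run over representatives of $\cC$. The lattice $t\Lambda$ is a self-dual fractional ideal. Choose a symplectic basis of it.

In this basis, $\phi_\infty$ is proportional to $e^{\pi i\,{}^txZ_tx}$, where $Z_t=go\in\mathbb H$. The Lagrangian $go$ is stable under $E$. So $A_t=\C^d/(\Z^d+Z_t\Z^d)$ is a principally polarized abelian variety with complex multiplication by $\cO_E$.

Each $\rho(x)$ with $x\in t\Lambda\otimes\widehat\Z$ acts on $\omega(t)\phi_f$ by a sign. So on $\Q^d$ this function is proportional to $\mathbf 1_{a+\Z^d}(x)e^{2\pi i\,b\cdot x}$ for some $a,b\in\frac12\Z^d$. Since the function is even, so is the characteristic $(a,b)$. Thus $\theta(t)$ is a nonzero multiple of
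\[
\sum_{x\in a+\Z^d}e^{\pi i\,{}^txZ_tx+2\pi i\,b\cdot x},
\]
which we call the distinguished theta constant of $A_t$.

If $L(1/2,\chi)=0$, then every $\theta(t)$ vanishes, by \eqref{relation} with $\mathcal G=1$.

Conversely, suppose that $L(1/2,\chi)\neq0$. Then the functional in (W3) for $\xi=1$ is nonzero. By (W2) it is a product of local invariant functionals. Each of these is nonzero on $\phi_v$: at a nonsplit place it is the projection to the invariant line, and at a split place it is an unramified Tate integral. Hence $\sum_t\theta(t)\neq0$. This proves the criterion.

All CM types of the fields in question are primitive, so each $A_t$ is simple. For $d=2$, an even theta constant vanishes only on a product of elliptic curves. For $d=3$, an even theta constant of a simple principally polarized abelian variety vanishes only if it is a hyperelliptic Jacobian. For both facts see \cite{Igu67}. Theorems~\ref{thmB} and \ref{thmC} follow. \qed

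\section{Theta Relations along Semialgebraic Arcs}\label{sec4}

Let $d\geq2$. For $\varphi\in\cS(\A_f^d)$ and $y\in\Mp(\R)$, put $\vartheta_\varphi(y)=\Theta(\varphi\otimes y\hk)$. For a subgroup $H\subset G^r$, let $\widetilde H$ be the connected Lie subgroup of $\Mp(\R)^r$ with the same Lie algebra as $H(\R)$.

\begin{prop}\label{prop4.1}
Let $\Xi(y_1,\dots,y_r)=\sum_ac_a\vartheta_{\varphi_a}(y_a)$ with $c_a\in\C$. Let $y:[0,1]\to\Mp(\R)^r$ be a continuous lift of a semialgebraic path that is real analytic on $(0,1)$. Suppose that $\Xi(y(s))=0$ for all $s$, and that $z(s)=y(s)o\in\mathbb H^r$ is not constant.

Then there is a connected $\Q$-subgroup $H\subset G^r$, normalized by the Mumford--Tate group of $z(0)$ and not fixing $z(0)$, such that $\Xi(hy(0))=0$ for all $h\in\widetilde H$.
\end{prop}

\subsection{Definability and Algebraicity}
Choose a torsion-free congruence subgroup $\Gamma\subset G(\Z)$ under which the finitely many functions $\vartheta_\varphi^2$ in question are left invariant. The quotient
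\[
\mathcal P=\Gamma\backslash(\mathbb H\times G(\C))
\]
is an algebraic variety, namely the bundle of symplectic frames of the de Rham homology of the universal abelian variety. The right action of $G(\C)$ is algebraic. So is the map $\kappa[Z,y]=y^{-1}Z$ to the Lagrangian Grassmannian, which records the Hodge filtration. Put
\[
\mathcal B=\kappa^{-1}(o)=\Gamma\backslash\{y\in G(\C):yo\in\mathbb H\}.
\]

\begin{lemma}\label{lem4.2}
The restriction of $\vartheta_\varphi^2$ to $\{y\in G(\R):yo\in\mathfrak F\}$ is definable in $\R_{\mathrm{an},\exp}$. Moreover, $\vartheta_\varphi^2$ extends to a regular function on $\mathcal B$.
\end{lemma}

\begin{proof}
Up to a scalar, $\hk$ is obtained from the Gaussian by applying operators $d\rho(v)$ with fixed $v\in\C^{2d}$, and $y\,d\rho(v)\,y^{-1}=d\rho(yv)$. Let $y$ have lower blocks $(C,D)$, and put $Z=yo$. Then
\begin{equation}\label{series}
\vartheta_\varphi(y)=\pm\det(iC+D)^{-1/2}\sum_{x\in\Q^d}\varphi(x)\,P(y,Z,x)\,e^{\pi i\,{}^txZx},
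\end{equation}
where $P$ is a fixed polynomial in the entries of $y$, $Z$ and $x$.

The sum is a finite combination, with coefficients polynomial in $(y,Z)$, of derivatives at $u=0$ of Riemann theta functions $\theta[a,b](u,Z)$ with rational characteristics. By \cite[Theorem 1.3]{PS13}, each $\theta[a,b]$ is definable for $Z\in\mathfrak F$ and $u$ in the fundamental parallelogram. Its derivatives at $u=0$ are then definable as limits. This proves the first assertion.

The square of \eqref{series} is holomorphic on the connected manifold $\{y\in G(\C):yo\in\mathbb H\}$, and is $\Gamma$-invariant by the identity theorem. Let $\mathsf P\subset G(\C)$ be the stabilizer of $o$. By \eqref{series}, the functions $q\mapsto\vartheta_\varphi^2(yq)$ lie in one finite-dimensional, translation-stable space $V$ of regular functions on $\mathsf P$. So $\vartheta_\varphi^2$ defines a holomorphic section of the algebraic vector bundle $\mathcal B\times^{\mathsf P}V$ on $\Gamma\backslash\mathbb H$. The boundary of the Satake compactification has codimension $d\geq2$, so this section is algebraic by Koecher's principle.
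\end{proof}

\subsection{Proof of Proposition \ref{prop4.1}}
Let $\mathcal D\subset\mathbb H^r$ be a weakly special subdomain of least dimension containing $z([0,1])$. Then $\dim\mathcal D>0$. By \cite{And92,Moo98}, we have $\mathcal D=H(\R)^+z(0)$, where $H\subset G^r$ is a connected semisimple $\Q$-group that is normal in the generic Mumford--Tate group of $\mathcal D$, and $\Gamma_H=\Gamma^r\cap H(\R)^+$ is Zariski dense in $H$. In particular, the Mumford--Tate group of $z(0)$ normalizes $H$.

The variety $\mathcal P_H=\Gamma_H\backslash(\mathcal D\times H(\C))$ is the period torsor over $\Gamma_H\backslash\mathcal D$. It maps algebraically to $\mathcal P^r$, and the image $\Sigma$ of $\mathcal D\times\{1\}$ is a horizontal leaf. We use the Ax--Schanuel theorem in the following form \cite[Theorem 1.1]{BT}; see also \cite{MPT19}.
\begin{quote}
Let $V\subset\mathcal P_H$ be an algebraic subvariety, and let $V'$ be an irreducible analytic component of $V\cap\Sigma$. If the image of $V'$ in $\Gamma_H\backslash\mathcal D$ lies in no proper weakly special subvariety, then $\dim V\geq\dim V'+\dim H$.
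\end{quote}

The Zariski closure in $G(\C)^r$ of the path is an irreducible curve. Let $Y$ be its smooth locus. Choose $s_0\in(0,1)$ with $y(s_0)\in Y$ and $z'(s_0)\neq0$, and let $\Delta\subset Y$ be a small disc around $y(s_0)$. By \eqref{series}, $\Xi$ extends holomorphically to a neighbourhood of $y(s_0)$ in $G(\C)^r$. By the identity theorem, $\Xi$ vanishes on $\Delta$, the set $Yo$ lies in the compact dual $\check{\mathcal D}=H(\C)z(0)$, and $\Delta o\subset\mathcal D$.

The map $\kappa:\mathcal P_H\to\check{\mathcal D}$ is $H(\C)$-equivariant, so it is smooth with fibres of dimension $\dim H$. Hence
\[
X=\{(y,p)\in Y\times\mathcal P_H:\kappa(p)=yo\}
\]
is smooth of dimension $1+\dim H$. It contains the analytic curve
\[
\Delta'=\{(y,[yo,1]):y\in\Delta\},
\]
whose projection to $\mathcal P_H$ is a curve in $\Sigma$. The image of this curve in $\Gamma_H\backslash\mathcal D$ lies in no proper weakly special subvariety. Otherwise, by analytic continuation, the whole path $z$ would lie in a smaller weakly special subdomain. By the Ax--Schanuel theorem, $\Delta'$ is therefore Zariski dense in the component $X^0$ of $X$ containing it.

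The map $(y,p)\mapsto p\cdot y$ is a morphism $X^0\to\mathcal B^r$. For $y\in\Delta$ and $h\in H(\C)$ near $1$, it sends $(y,[hyo,h])$ to the class of $hy$. Pull $\Xi$ back to a holomorphic germ on $X^0$ at the centre of $\Delta'$. By Lemma~\ref{lem4.2}, this germ is algebraic over the ring of regular functions on $X^0$, and it vanishes on $\Delta'$.

If the germ were nonzero, a polynomial equation of least degree for it would have a nonzero constant term. That term would vanish on $\Delta'$, contradicting Zariski density. So $\Xi(hy)=0$ for $(h,y)$ near $(1,y(s_0))$. By real analyticity, $\Xi(hy(s))=0$ on $\widetilde H\times(0,1)$. Now let $s\to0$. \qed

\section{Independence of Theta Translates}\label{sec5}

Let $E$ be generic, and let $\phi=\phi_f\otimes\phi_\infty$ be as in Proposition~\ref{prop3.1}. We show that the identity produced by Proposition~\ref{prop4.1} cannot hold for translates of $\phi_f$.

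\begin{prop}\label{prop5.1}
Let $H\subset\mathrm{Sp}(W)^r$ be a connected $\Q$-subgroup that is normalized, but not centralized, by the diagonal copy of $T$. Let $t_1,\dots,t_r\in T(\A_f)$ have distinct classes in $\cC$. Let $f_1,\dots,f_r\in\cS(\R^d)$ be nonzero and have the parity of $\phi_\infty$. Then
\begin{equation}\label{sum}
\sum_{a=1}^r\Theta\big(\omega(t_a)\phi_f\otimes h_af_a\big)
\end{equation}
is not identically zero for $h\in\widetilde H$.
\end{prop}

\subsection{A Hilbert Modular Subgroup}
The following lemma adapts an argument of Chai and Oort \cite{CO12} to products. Put $\mathfrak h=\operatorname{Lie}H$.

\begin{lemma}\label{lem5.2}
There are a nonempty set $I\subset\{1,\dots,r\}$ and elements $\alpha_a\in E^\times$ for $a\in I$, one of which is $1$, with the following property. For every $X\in\mathfrak{sl}_F(E)$, the algebra $\mathfrak h$ contains the tuple with entries $\alpha_aX\alpha_a^{-1}$ for $a\in I$ and $0$ elsewhere.
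\end{lemma}

\begin{proof}
Let $e_j=\sigma_j|_T$, written additively. The roots of $T$ in $\mathfrak{sp}(W)$ are $\pm2e_j$ and $\pm e_i\pm e_j$. The element $s_j$ negates $e_j$ and fixes the other $e_i$.

By hypothesis, $\mathfrak h_{\overline\Q}$ contains a nonzero vector $X$ whose weight is a root. If that root is $\pm e_i\pm e_j$, then $s_jX$ has weight $\pm e_i\mp e_j$ and has the same nonzero coordinates as $X$. So $[X,s_jX]$ is nonzero, of weight $\pm2e_i$. In all cases, the sum of the weight spaces of $\mathfrak h$ for the long roots is nonzero. This sum is defined over $\Q$.

The long root spaces of $\mathfrak{sp}(W)$ span the space of maps $X_u:w\mapsto u\bar w$ with $u\in E$. Hence
\[
\mathfrak m=\{u\in E^r:(X_{u_a})_a\in\mathfrak h\}\neq0.
\]
For $\lambda\in\operatorname{Lie}T=\{\lambda\in E:\bar\lambda=-\lambda\}$, we have
\[
[\lambda,X_u]=X_{2\lambda u},\qquad[X_{\lambda u},X_u]=2\lambda u\bar u.
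\]
The first identity shows that $\mathfrak m$ is an $E$-subspace. The two together show that $(u_a^2\bar u_a)_a\in\mathfrak m$ whenever $u\in\mathfrak m$.

Choose a nonzero $u\in\mathfrak m$ with minimal support $I$, scaled so that one coordinate is $1$. Then $(u_a^2\bar u_a-u_a)_a$ has smaller support, so it is zero. Thus $u_a\bar u_a=1$ for $a\in I$, and we may write $u_a=\alpha_a/\bar\alpha_a$. Since $\alpha_aX_v\alpha_a^{-1}=X_{vu_a}$, the assertion holds for every $X=X_v$. These maps generate $\mathfrak{sl}_F(E)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop5.1}}
Suppose that \eqref{sum} vanishes identically. Let $\mathsf S$ be the universal cover of $\mathrm{SL}_F(E)(\R)\simeq\mathrm{SL}_2(\R)^d$. Lemma~\ref{lem5.2} gives a homomorphism $\mathsf S\to\widetilde H$, along which we pull \eqref{sum} back.

For $w\in E^\times$ and $b\in F\otimes\R$, put $N_{w,b}(x)=b\langle w,x\rangle_F\,w$. Consider the model $\cS(\A_F)$ given by a symplectic $F$-basis with first vector $w$. In it, $\exp N_{w,b}$ acts as multiplication by $e^{\pi i\Tr(bx_\infty^2)}$. Moreover,
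\[
\alpha N_{1,b}\,\alpha^{-1}=N_{\alpha,\,b/(\alpha\bar\alpha)}.
\]
Evaluate \eqref{sum} at $\exp(N_{1,b})h$, with $h\in\mathsf S$ fixed. The terms with $a\notin I$ are constant in $b$. A term with $a\in I$ is an absolutely convergent series in the characters
\[
b\mapsto e^{\pi i\Tr(bx^2/(\alpha_a\bar\alpha_a))},\qquad x\in F.
\]
So the character $e^{\pi i\Tr(bx^2)}$ with $x\in F^\times$ appears only for $a$ in the nonempty set $I'=\{a\in I:\alpha_a\bar\alpha_a\in F^{\times2}\}$.

For $a\in I'$, multiply $\alpha_a$ by an element of $F^\times$ so that $\alpha_a\in T(\Q)$. This does not change conjugation by $\alpha_a$. Since $\omega(\alpha_a)$ preserves $\Theta$, the terms with $a\in I'$ add up to $\Theta(\exp(N_{1,b})h\Psi)$, where
\[
\Psi=\sum_{a\in I'}\omega(\alpha_a)^{-1}\big(\omega(t_a)\phi_f\otimes f_a\big).
\]
The function $\Psi$ is even. Work in the model with $w=1$. The coefficient of $e^{\pi i\Tr(bx^2)}$ is $2(h\Psi)(x)$, so $(h\Psi)(x)=0$ for all $x\in F^\times$ and $h\in\mathsf S$.

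Taking $h$ diagonal, we find that $\Psi(x_f,yx_\infty)=0$ for all $x\in F^\times$ and all totally positive $y\in F\otimes\R$. These points are dense in $\A_F$, because a coset of an ideal meets every orthant. Hence $\Psi=0$.

The elements $\alpha_a^{-1}t_a$ are distinct modulo $K_T$. To reach a contradiction, it therefore suffices to show that the vectors $\omega(t)\phi_f$, for $t\in T(\A_f)/K_T$, are linearly independent. This group is a direct sum of one copy of $\Z$ for each split place, and $\phi_f$ is a pure tensor. So we may consider one split place $v$, with uniformizer $\varpi$. A linear relation among the $\omega_v(\varpi)^n\phi_v$ would produce an eigenvector of $\omega_v(\varpi)$ in $\cS(F_v)$. By (W1), its support would be a nonempty compact open set stable under multiplication by $\varpi^{\pm1}$. There is no such set. \qed

\section{Point Counting and the Proof of Theorem \ref{thmA}}\label{sec6}

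Let $E$ be generic, and let $\chi$ satisfy \eqref{hyp} with $\epsilon(\chi)=1$. Write $D=D_E$.

\subsection{Heights of CM Frames}
Take $\delta$, $\Lambda$ and $\phi$ as in Proposition~\ref{prop3.1}. The lattice $g^{-1}\Lambda$ has covolume one, so Minkowski's theorem gives a nonzero $\alpha\in\Lambda$ with $\|g^{-1}\alpha\|\ll1$. Replace $(\delta,\Lambda)$ by the isomorphic pair $(\delta\alpha\bar\alpha,\alpha^{-1}\Lambda)$. We may thus assume that
\begin{equation}\label{norm}
1\in\Lambda,\qquad|\sigma_j\delta|\ll1\quad(1\leq j\leq d).
\end{equation}
Identify $\Lambda$ with $\Z^{2d}$ by a symplectic basis, and put $Z=go$. The complex structure attached to $Z$ lies in $T(\R)$. The Hodge cocharacter of $Z$ and its conjugate by $s_j$ differ, up to sign, by the cocharacter of $T$ dual to $e_j$. Hence the Mumford--Tate group of $Z$ contains $T$.

For $t\in T(\A_f)$, choose $\gamma_t\in G(\Q)$ with $\gamma_tt\in G(\widehat\Z)$ and $\gamma_tZ\in\mathfrak F$. Put $g_t=\gamma_tg$. The second part of the next lemma is a version for frames of the height bound of Pila and Tsimerman \cite{PT13}.

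\begin{lemma}\label{lem6.1}
If $g_to=g_{t'}o$, then $t$ and $t'$ have the same class in $\cC$. If $t=x/\bar x$, where $x$ generates an integral ideal of norm at most $D$, then the entries of $g_t$ are algebraic numbers of degree $O(1)$ and multiplicative height at most $D^{O(1)}$.
\end{lemma}

\begin{proof}
If $g_to=g_{t'}o$, then $\gamma=\gamma_{t'}^{-1}\gamma_t$ fixes $Z$. It therefore commutes with the Mumford--Tate group of $Z$, and so lies in $T(\Q)$. Then $t'^{-1}\gamma t\in T(\A_f)\cap G(\widehat\Z)\subset K_T$. This proves the first assertion.

By \eqref{norm} we have $M\cO_E\subset\Lambda$. Self-duality then gives $MD\delta\Lambda\subset\cO_E$. In particular $MD\delta$ is a nonzero algebraic integer whose conjugates are $O(D)$. It follows that $|\sigma_j\delta|\geq D^{-O(1)}$, and that $t\Lambda\subset n^{-1}\cO_E$ for a positive integer $n\leq D^{O(1)}$. By \eqref{frame}, every nonzero $w\in t\Lambda$ satisfies $\|g^{-1}w\|\geq D^{-O(1)}$.

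The columns of $g_t^{-1}$ are the vectors $g^{-1}w_i$ for a basis $w_1,\dots,w_{2d}$ of $t\Lambda$. Write $g_to=X+iY$. The squared lengths of these columns are the diagonal entries of $Y^{-1}$ and of $Y+XY^{-1}X$. On $\mathfrak F$ we have $X\ll1$ and $Y_{jj}\gg1$, and $Y$ is comparable to its diagonal part. Hence $\prod_i\|g^{-1}w_i\|\ll1$. With the lower bound above, this gives $\|g^{-1}w_i\|\leq D^{O(1)}$ for every $i$.

So $\delta$ and the $w_i$ have denominators and conjugates bounded by $D^{O(1)}$. The second assertion follows from \eqref{frame}, since the entries of $g_t$ are those of $g_t^{-1}$ up to sign and order.
\end{proof}

\subsection{The Counting Theorem}
We use the form of the Pila--Wilkie theorem due to Habegger and Pila \cite[Corollary 7.2]{HP16}.
\begin{quote}
Let $X_c\subset\R^{n_1}\times\R^{n_2}$ be a definable family, with projections $\pi_1$ and $\pi_2$. Let $\ell\geq1$ and $\varepsilon>0$. There is a constant $C$, independent of $c$, with the following property. Suppose that $\Omega\subset X_c$, that the points of $\pi_1(\Omega)$ have algebraic coordinates of degree at most $\ell$ and height at most $B$, and that $\#\pi_2(\Omega)>CB^\varepsilon$. Then there is a continuous path $\beta:[0,1]\to X_c$ such that $\pi_1\beta$ is semialgebraic and real analytic on $(0,1)$, $\pi_2\beta$ is not constant, and $\pi_2\beta(0)\in\pi_2(\Omega)$.
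\end{quote}

\subsection{Proof of Theorem \ref{thmA}}
If $\epsilon(\chi)=-1$, the central value vanishes by the functional equation. So suppose that $\epsilon(\chi)=1$ and $L(1/2,\chi)=0$. We show that $D\ll1$. This suffices, by Hermite's theorem.

By Minkowski's bound, every class in $\cC$ has a representative $x/\bar x$ with $x$ integral of norm at most $D^{1/2}$. Fix such representatives. Let $t_1,\dots,t_r$ be those of the subgroup $\mathcal G$ of Proposition~\ref{prop2.1}(a), so that $r\ll1$. Let $t_0$ run over all the representatives. Lemma~\ref{lem6.1} applies to every product $t_0t_a$.

For $t\in T(\A_f)$, write $\omega(t)=c(t)\tilde t$, where $\tilde t\in\Mp(\A_f)$ lifts $t$. The scalar $c(t)\in\C^\times$ is defined up to sign, and $c(tt')=\pm c(t)c(t')$. Since $\gamma_tt\in G(\widehat\Z)$,
\begin{equation}\label{reduce}
(\gamma_t)_f\,\omega(t)\phi_f=c(t)\varphi_t\qquad\text{for some }\varphi_t\in\mathcal F.
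\end{equation}
The invariance of $\Theta$ gives $\theta(t)=\pm c(t)\vartheta_{\varphi_t}(\tilde g_t)$, where $\tilde g_t$ is either lift of $g_t$. Dividing \eqref{relation} by $c(t_0)$, we obtain
\begin{equation}\label{final}
\sum_{a=1}^r\pm\,c_a\,\vartheta_{\varphi_{t_0t_a}}(\tilde g_{t_0t_a})=0,\qquad c_a=c(t_a).
\end{equation}
The coefficients $c_a$ do not depend on $t_0$. By \eqref{size} and the pigeonhole principle, there is a set of $\gg D^{1/5}$ representatives $t_0$ on which $(\varphi_{t_0t_a})_a$ equals one fixed tuple $(\varphi_a)_a\in\mathcal F^r$. We restrict $t_0$ to this set.

For $c\in\C^r$, let $X_c$ be the set of pairs $(y,z)\in G(\R)^r\times\mathfrak F^r$ such that $z=yo$ and $\sum_ac_a\vartheta_{\varphi_a}(\tilde y_a)=0$ for some choice of lifts $\tilde y_a$. By Lemma~\ref{lem4.2} this is a definable family. It is determined by $r$, $\mathbf k$ and $(\varphi_a)_a$, so it belongs to a finite list that depends only on $d$ and $N$.

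By \eqref{final}, each $t_0$ gives a point of $X_c$ with $y=(g_{t_0t_a})_a$. By Lemma~\ref{lem6.1}, these $y$ have bounded degree and height at most $D^{O(1)}$, and the corresponding $z$ are distinct. Suppose that $D$ is large. The counting theorem, with $\varepsilon$ small in terms of $d$ and $N$, then gives a path $(y(s),z(s))$ in $X_c$. Here $z$ is not constant, and for one of our $t_0$,
\[
z(0)=(\gamma_1Z,\dots,\gamma_rZ),\qquad\gamma_a=\gamma_{t_0t_a}.
\]
The path $y$ has $2^r$ continuous lifts to $\Mp(\R)^r$. By analyticity, $\sum_ac_a\vartheta_{\varphi_a}$ vanishes identically along one of them. Proposition~\ref{prop4.1} now gives a group $H$ with
\[
\sum_ac_a\,\Theta\big(\varphi_a\otimes h_a\,y_a(0)\hk\big)=0\qquad(h\in\widetilde H).
\]

Put $\gamma=(\gamma_a)_a$ and $H'=\gamma^{-1}H\gamma$. Apply $\gamma_a^{-1}$ inside the $a$-th term and use \eqref{reduce}. This gives
\[
\sum_a\Theta\big(\omega(t_0t_a)\phi_f\otimes h_af_a\big)=0\qquad(h\in\widetilde{H'}),
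\]
where $f_a$ is a nonzero multiple of $(\gamma_a)_\infty^{-1}y_a(0)\hk$. In particular $f_a$ has the parity of $\phi_\infty$.

The group $H'$ is normalized by the Mumford--Tate group of $(Z,\dots,Z)$, and hence by the diagonal copy of $T$. It is not centralized by $T$, for otherwise it would commute with the complex structure and fix $(Z,\dots,Z)$. The classes of the $t_0t_a$ in $\cC$ are distinct. This contradicts Proposition~\ref{prop5.1}. Hence $D\ll1$. \qed

\end{document}
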